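\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,geometry}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\S{\mathbb S}
\def\M{\mathcal M}\def\B{\mathcal B}\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}\def\curl{\operatorname{curl}}
\def\proof{\noindent\textbf{Proof. }}
\def\QED{\hfill$\square$\medskip}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\begin{document}
\title{Chiral magnetic skyrmions of every degree\\ in a tilted field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small{\bf Abstract.}
We minimize the energy of a planar chiral magnet among maps $\R^2\to\S^2$ of prescribed degree. The energy consists of exchange, Dzyaloshinskii--Moriya and Zeeman terms. Below a critical field strength, the infimum is $-\infty$ in every degree. Above it, we prove that the infimum is achieved in every degree, as soon as the field is not perpendicular to the plane. The main step is to show that any two nonconstant critical points can be joined with a strict saving of energy.}

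\section{Introduction}

We fix vectors $D_1,D_2\in\R^3$, a direction $\nu\in\S^2$ and a number $h>0$. On the set
$$
\M=\{m:\R^2\to\S^2~|~v:=m-\nu\in H^1(\R^2;\R^3)\}
$$
we consider the functional
\begin{equation}\label{eq:E}
E(m)=\int_{\R^2}\Big(\frac12|\nabla v|^2+\sum_{j=1}^2D_j\cdot(\partial_jv\times v)+\frac h2|v|^2\Big)dx .
\end{equation}
This is the energy of a chiral magnetic film in the applied field $h\nu$. The middle term is the Dzyaloshinskii--Moriya interaction, written modulo a divergence. It has two standard forms, with $\kappa>0$.

\medskip
\noindent$-$ The \textit{bulk} interaction $\kappa\,m\cdot\curl m$ corresponds to $D_1=\kappa e_1$, $D_2=\kappa e_2$.

\medskip
\noindent$-$ The \textit{interfacial} interaction $\kappa\sum_{j=1}^2(m_3\partial_jm_j-m_j\partial_jm_3)$ corresponds to $D_1=-\kappa e_2$, $D_2=\kappa e_1$.

\medskip
The degree
$$
\deg m=\frac1{4\pi}\int_{\R^2}m\cdot(\partial_1m\times\partial_2m)\,dx
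$$
splits $\M$ into the classes $\M_k=\{\deg m=k\}$, $k\in\Z$. We ask for which $k$ the infimum
$$
I_k=\inf_{m\in\M_k}E(m)
$$
is achieved. The following cases have been studied.

\medskip
\noindent$-$ \textit{Unit degree.} For $\nu=e_3$, the bulk interaction and $h>\kappa^2$, Melcher \cite{Me} proved that $I_{-1}$ is achieved. Related models are treated in \cite{DM,Ho,BMS,DIL}. Uniqueness and symmetry of unit degree minimizers were recently obtained in \cite{Du,DMSS,Li}.

\medskip
\noindent$-$ \textit{The potential $(1-m_3)^2$.} If the Zeeman term is replaced by this degenerate potential, there are explicit solutions at a critical coupling \cite{BRS}. The minimal energy in each degree is computed in \cite{IMRS}.

\medskip
\noindent$-$ \textit{Bounded domains.} Muratov, Simon and Slastikov \cite{MuSS} found minimizers of higher degree in large or slender domains, in a model with perpendicular anisotropy. They leave open the question of how skyrmions interact, observing that it calls for an analysis of splitting on the whole plane.

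\medskip
\noindent$-$ \textit{Tilted fields.} Simulations show that skyrmions then attract each other and can coexist with antiskyrmions \cite{KK,Ka}. Barton-Singer and Schroers \cite{BS} derived an oscillating long range interaction potential from the linearized equation, under assumptions on the tails of the solutions.

\medskip
To our knowledge, no minimizer of (\ref{eq:E}) with $|k|\ge2$ was known on the plane. We solve the existence problem in all degrees when the field is tilted.

We put
$$
a_j=D_j\cdot\nu,\qquad a=(a_1,a_2),\qquad b_j=D_j-a_j\nu,\qquad
\kappa=\max_{|\xi|=1}|\xi_1D_1+\xi_2D_2| ,
$$
and introduce the assumptions
$$
H1)\quad a\neq0,\qquad\qquad H2)\quad b_2\neq\nu\times b_1~\text{ and }~b_2\neq-\nu\times b_1 .
$$
For the bulk and the interfacial interactions, each of them is equivalent to $\nu\ne\pm e_3$, see Appendix \ref{A:ex}. The critical field is
$$
h_*=\inf\{h>0~|~E\ge0\text{ on }\M_0\}.
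$$
We begin with some elementary facts about $I_k$.

\begin{Theorem}\label{T:1}
One has $|a|^2\le h_*\le\kappa^2$, and for every $h>0$
\begin{equation}\label{eq:sub}
I_{\pm1}\le4\pi,\qquad I_{k+l}\le I_k+I_l\quad\text{for }k,l\in\Z .
\end{equation}
Moreover,
\begin{itemize}
\item[$i)$] if $h<h_*$, then $I_k=-\infty$ for every $k$;
\item[$ii)$] if $h>h_*$, then $\|m-\nu\|^2_{H^1}\le c\,(E(m)+4\pi|\deg m|)$ on $\M$;
\item[$iii)$] if $H2)$ holds, then $I_1<4\pi$ and $I_{-1}<4\pi$.
\end{itemize}
\end{Theorem}

For $h>h_*$, minimizing sequences are therefore bounded, but they may lose compactness in two ways. They may concentrate into harmonic spheres, at the cost of $4\pi$ per unit of degree. This is prevented by $iii)$, as in \cite{Me}. They may also split into pieces that drift apart. This is the main difficulty, because the pieces are unknown solutions of unknown degrees. The next theorem deals with all possible pieces at once.

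\begin{Theorem}[Binding]\label{T:2}
Assume $H1)$ and $h>|a|^2$. If $m^1,m^2\in\M$ are nonconstant critical points of $E$, then there exists $m\in\M$ such that
$$
\deg m=\deg m^1+\deg m^2,\qquad E(m)<E(m^1)+E(m^2).
$$
\end{Theorem}

No symmetry, minimality or nondegeneracy of $m^1,m^2$ is required. The proof makes the oscillating interaction of \cite{BS} rigorous. Its coefficient is a product of far field amplitudes, and the decisive point is that these cannot vanish on any arc of directions (Lemma \ref{L:Rellich}). The plan of combining an asymptotic interaction formula with unique continuation comes from the work of Manton, Schroers and Singer \cite{MSS} on the Skyrme model.

We can now state the main result.

\begin{Theorem}[Existence]\label{T:3}
Assume $H1)$, $H2)$ and $h>h_*$. Then
\begin{itemize}
\item[$i)$] $I_k$ is achieved for every $k\in\Z$, and the minimizers are smooth;
\item[$ii)$] every minimizing sequence for $I_k$ has a subsequence which, after translations, converges in $\nu+H^1$;
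\item[$iii)$] $I_{k+l}<I_k+I_l$ for all nonzero integers $k,l$.
\end{itemize}
\end{Theorem}

\begin{Corollary}\label{C:tilt}
For the bulk or the interfacial interaction and any $\nu\neq\pm e_3$, minimizers exist in every degree whenever $h>h_*$. In particular this holds for all $h>\kappa^2$.
\end{Corollary}

By Theorem \ref{T:1}, the range of $h$ is optimal up to the endpoint. The tilt may be arbitrarily small, but it cannot be zero. For the bulk interaction the picture is as follows.
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
\it Field&\it The infimum $I_k$&\it Reference\\ \hline\hline
$h<h_*$&equals $-\infty$ for every $k$&Theorem \ref{T:1}\\ \hline
$h>h_*$, $\nu\ne\pm e_3$&is achieved for every $k$&Theorem \ref{T:3}\\ \hline
$h\ge\kappa^2$, $\nu=e_3$&is not achieved for any $k\ge1$&Proposition \ref{P:normal}\\ \hline
\end{tabular}
\end{center}
We do not treat the endpoint $h=h_*$, nor energies with an additional anisotropy term.

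\medskip
Theorem \ref{T:1} is proved in Section \ref{S:1}. Section \ref{S:23} starts with two lemmas on the tails of critical points and continues with the proofs of Theorems \ref{T:2} and \ref{T:3}. Section \ref{S:limit} describes two limiting cases in which existence fails. Appendix \ref{A:ex} lists examples, and Appendix \ref{A:tools} states the results that we quote.

\medskip
The letter $c$ stands for a positive constant that may change from line to line. Integrals are over $\R^2$ unless otherwise indicated. We identify the plane $\nu^\perp$ with $\C$, in such a way that $\nu\times\,$ is multiplication by $i$. We write
$$
v=\psi+w\nu\quad\text{with }\psi\in\nu^\perp,\qquad\qquad
\Gamma(u)=u+\sqrt{1-|u|^2}\,\nu\quad\text{for }u\in\nu^\perp,~|u|<1 .
$$

\section{Proof of Theorem \ref{T:1}}\label{S:1}

We need a way to cut a map along a circle.

\begin{Lemma}\label{L:cut}
Let $m\in\M$ and $T\ge2$, and assume that $\delta:=T^{-1/2}\|v\|_{H^1}$ is small enough. There exist $\rho\in(T,2T)$ and $m',m''\in\M$ such that
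$$
m'=m\text{ in }B_\rho,\qquad m''=m\text{ outside }B_\rho,\qquad m'=\nu\text{ outside }B_{\rho+1},
$$
$$
\|m'-\nu\|_{H^1(\R^2\setminus B_\rho)}+\|m''-\nu\|_{H^1(B_\rho)}\le c\delta ,
$$
$$
\deg m=\deg m'+\deg m'',\qquad |E(m)-E(m')-E(m'')|\le c\delta^2 .
$$
\end{Lemma}

\proof
By Fubini's theorem we can choose $\rho$ with $\|v\|_{H^1(\partial B_\rho)}\le\delta$. Then $|v|\le c\delta\le\frac12$ on $\partial B_\rho$. Put
$$
u(x)=\big(1-\big||x|-\rho\big|\big)_+\,v\Big(\frac{\rho x}{|x|}\Big),\qquad m^\circ=\frac{\nu+u}{|\nu+u|}.
$$
We have $m^\circ=m$ on $\partial B_\rho$ and $\|m^\circ-\nu\|_{H^1}\le c\delta$. Hence $|E(m^\circ)|\le c\delta^2$ and $\deg m^\circ=0$. Let $m'=m^\circ$ outside $B_\rho$ and $m''=m^\circ$ in $B_\rho$. Then $E(m')+E(m'')=E(m)+E(m^\circ)$, and the same identity holds for the degree.
\QED

\paragraph{Step 1: subadditivity.}
Letting $T\to\infty$ in Lemma \ref{L:cut}, we see that the maps which equal $\nu$ outside a compact set are dense in each $\M_k$. Placing two such maps far apart gives $I_{k+l}\le I_k+I_l$.

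\paragraph{Step 2: the degrees $\pm1$.}
We use a truncated harmonic sphere, as in \cite{Me,Ho}. Fix $s\in\{1,-1\}$ and a unit vector $\tau_1\in\nu^\perp$, and let $\tau_2=s\,\nu\times\tau_1$. For $\eps\in(0,1)$ and $r=|x|$ put
$$
m=\cos\Theta\,\nu+\sin\Theta\,\frac{x_1\tau_1+x_2\tau_2}{r},\qquad
\tan\frac{\Theta(r)}2=\eps\Big(\frac1r-r\Big)_+ .
$$
The angle $\Theta$ decreases from $\pi$ to $0$ on $[0,1]$, and $\deg m=-s$. In $B_1$ we have
$$
\frac12|\nabla m|^2=\frac12\Big(\Theta'+\frac{\sin\Theta}r\Big)^2-\frac{\Theta'\sin\Theta}r,\qquad
\Big|\Theta'+\frac{\sin\Theta}r\Big|\le4\eps,\qquad |v|^2\le\frac{4\eps^2}{\eps^2+r^2}.
$$
Thus the first and the last terms in (\ref{eq:E}) contribute at most $4\pi+c\eps^2\log(2/\eps)$.

Since $\psi$ is odd, $\int\partial_j\psi\times\psi=0$. An integration by parts then gives
$$
\int\partial_jv\times v=2\int\partial_jw~\nu\times\psi=2\pi J\,\nu\times\tau_j,\qquad
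J=\int_0^1(-\Theta')\sin^2\Theta~r\,dr .
$$
Where $\Theta\le\pi/2$ we have $r\ge\eps/2$, so $J\ge\pi\eps/8$. Further,
$$
\sum_jD_j\cdot(\nu\times\tau_j)=-\tau_1\cdot(\nu\times b_1+s\,b_2).
$$
With the best choice of $\tau_1$ we obtain
$$
I_{-s}\le4\pi-\frac{\pi^2}4\,|\nu\times b_1+s\,b_2|\,\eps+c\eps^2\log(2/\eps).
$$
Taking $\eps$ small proves $iii)$ and completes (\ref{eq:sub}). In particular, $I_k\le4\pi|k|$ for all $k$.

\paragraph{Step 3: the critical field.}
By Plancherel's theorem,
\begin{equation}\label{eq:DMI}
\Big|\sum_j\int D_j\cdot(\partial_jv\times v)\Big|\le\kappa\|\nabla v\|_{L^2}\|v\|_{L^2},
\end{equation}
whence $h_*\le\kappa^2$. For $\varphi\in C^\infty_c(\R^2)$ and small $t>0$, the map $\Gamma(te^{ia\cdot x}\varphi)$ has degree zero and energy
$$
\frac{t^2}2\int\big(|\nabla\varphi|^2+(h-|a|^2)|\varphi|^2\big)+O(t^3).
$$
If $h<|a|^2$, this is negative for suitable $\varphi$ and $t$. Hence $h_*\ge|a|^2$.

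If $h<h_*$, then $I_0<0$. Now $I_0\le2I_0$ forces $I_0=-\infty$, and $I_k\le I_k+I_0$ gives $i)$.

If $h>h_*$, fix $h'\in(h_*,h)$, and denote by $E'$ and $I'_k$ the energy and the infima for the field $h'$. For $m\in\M_k$ we have $0=I'_0\le E'(m)+I'_{-k}\le E'(m)+4\pi|k|$. Therefore
$$
\frac{h-h'}2\|v\|_{L^2}^2\le E(m)+4\pi|k| .
$$
By (\ref{eq:DMI}) we also have $\frac14\|\nabla v\|^2_{L^2}\le E(m)+\kappa^2\|v\|^2_{L^2}$, and $ii)$ follows.
\QED

\section{Proofs of the binding and existence results}\label{S:23}

Throughout this section $h>|a|^2$. We set
$$
\mu=\sqrt{h-|a|^2},\qquad\beta=\tfrac9{10}\,\mu .
$$
We call $m\in\M$ a critical point if $E\big((m+t\zeta)/|m+t\zeta|\big)$ is stationary at $t=0$ for every $\zeta\in H^1\cap L^\infty$ with $\zeta\cdot m=0$. Minimizers in $\M_k$ are critical points, since these variations preserve the degree. A critical point is a weak solution of
\begin{equation}\label{eq:EL}
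-\Delta v+2\sum_jD_j\times\partial_jv+hv=\lambda m,\qquad
\lambda=|\nabla m|^2+2\sum_jm\cdot(D_j\times\partial_jm)+h\,m\cdot v .
\end{equation}
The component of (\ref{eq:EL}) in $\nu^\perp$ reads
\begin{equation}\label{eq:psi}
L\psi:=-\Delta\psi+2i\,a\cdot\nabla\psi+h\psi=f,\qquad f:=\lambda\psi+2\sum_j\partial_jw~\nu\times b_j .
\end{equation}
Following \cite{BS}, we remove the first order term by a change of phase:
\begin{equation}\label{eq:phi}
\phi=e^{-ia\cdot x}\psi,\qquad g=e^{-ia\cdot x}f,\qquad -\Delta\phi+\mu^2\phi=g .
\end{equation}

\begin{Lemma}\label{L:decay}
Every critical point is smooth and satisfies, on the whole plane,
$$
|v|+|\nabla v|\le c\,e^{-\beta|x|},\qquad |g|\le c\,e^{-\beta|x|}|\phi|\le c\,e^{-2\beta|x|}.
$$
\end{Lemma}

\proof
Equation (\ref{eq:EL}) has the form $-\Delta v=\Omega\cdot\nabla v+F$, where $\Omega_{il}=m_i\nabla m_l-m_l\nabla m_i$ and $|F|\le c(|v|+|\nabla v|)$. By Proposition \ref{P:ST}, $v\in W^{2,3/2}_{\rm loc}\subset W^{1,6}_{\rm loc}$. Thus $\Delta v\in L^3_{\rm loc}$, $v\in W^{2,3}_{\rm loc}\subset C^{1,1/3}_{\rm loc}$, and smoothness follows by Schauder theory. Since $\|v\|_{H^1(B_1(x))}\to0$ as $|x|\to\infty$, the estimate in Proposition \ref{P:ST} and the same bootstrap show that $|v|+|\nabla v|\to0$ at infinity.

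We have $\partial_jw=(\nu-(\nu\cdot m)m)\cdot\partial_jm$ and $|\nu-(\nu\cdot m)m|=|\psi|$. Hence $|\nabla w|\le|\psi||\nabla m|$, and (\ref{eq:psi}) gives
\begin{equation}\label{eq:g}
|g|\le c\,(|v|+|\nabla v|)\,|\phi|\quad\text{on }\R^2 .
\end{equation}
By Kato's inequality, $\Delta|\phi|\ge\beta^2|\phi|$ outside a large ball. Comparison with the supersolution $e^{-\beta|x|}$ yields $|\phi|\le ce^{-\beta|x|}$. As $|\Delta\phi|\le c|\phi|$, interior estimates give the same bound for $\nabla\phi$. Finally, $m=\Gamma(\psi)$ for large $|x|$. This gives the first assertion, and the second follows from (\ref{eq:g}).
\QED

Since $2\beta>\mu$, we can define the \textit{far field amplitude} of a critical point as the continuous function
$$
A(\omega)=\int e^{\mu\,\omega\cdot x}g(x)\,dx,\qquad\omega\in\S^1 .
$$
The next lemma is a theorem of Rellich type, compare with \cite{Ve}. Its proof has the usual two steps \cite{FH}: we first obtain decay faster than any exponential, and then exclude it.

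\begin{Lemma}\label{L:Rellich}
If the critical point $m$ is not constant, then the open set $\{A\neq0\}$ is dense in $\S^1$.
\end{Lemma}

\proof
Suppose that $A$ vanishes on an open arc. We only use the last equation in (\ref{eq:phi}) and Lemma \ref{L:decay}, so we may rotate the coordinates and assume that the arc contains $(1,0)$. Put
$$
N(t)=\|\phi(t,\cdot)\|_{L^2(\R)},\qquad G(t)=\|g(t,\cdot)\|_{L^2(\R)},\qquad M(\sigma)=\sup_{t\in\R}e^{\sigma t}N(t).
$$
Then $M(0)<\infty$ and $G(t)\le c_0e^{-\beta|t|}N(t)$ for some $c_0>0$. We claim that if $\tau\ge0$, $M(\tau)<\infty$ and $0\le\sigma\le\tau+\beta/4$, then
\begin{equation}\label{eq:claim}
M(\sigma)\le\frac1{2\mu}\int_\R e^{\sigma t}G(t)\,dt<\infty .
\end{equation}
The integral is finite because $N(t)\le c\min\{1,e^{-\tau t}\}$.

Let a hat denote the Fourier transform in $x_2$, and let $\gamma=\gamma(\eta)=\sqrt{\mu^2+\eta^2}$. The function $\hat\phi(\cdot,\eta)$ is a bounded solution of $-\hat\phi''+\gamma^2\hat\phi=\hat g$, so
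\begin{equation}\label{eq:rep}
\hat\phi(x_1,\eta)=\frac1{2\gamma}\int_\R e^{-\gamma|x_1-t|}\,\hat g(t,\eta)\,dt .
\end{equation}
By the Minkowski inequality and Plancherel's theorem, (\ref{eq:claim}) follows once we show that
\begin{equation}\label{eq:point}
e^{\sigma x_1}|\hat\phi(x_1,\eta)|\le\frac1{2\mu}\int_\R e^{\sigma t}|\hat g(t,\eta)|\,dt\qquad\text{for all }x_1,\eta\in\R .
\end{equation}
If $\gamma(\eta)\ge\sigma$, this is immediate from (\ref{eq:rep}).

To treat the remaining $\eta$, we may assume $\sigma>\mu$. The set $\{\eta\in\R~|~\gamma(\eta)\le\sigma\}$ is a compact interval containing $0$. On a thin connected complex neighbourhood $\mathcal U$ of it, $\gamma$ is holomorphic, $0<\Re\gamma<\tau+\beta/3$ and $|\operatorname{Im}\eta|<\beta/4$. Consider
$$
\Phi(\eta)=\int e^{\gamma(\eta)x_1-i\eta x_2}g(x)\,dx,\qquad\eta\in\mathcal U .
$$
Since $|g|\le ce^{-\beta(|x_1|+|x_2|)/2}|\phi|$, the integrand is bounded, uniformly in $\eta$, by
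$$
c\max\{1,e^{(\tau+\beta/3)x_1}\}\,e^{-\beta|x_1|/2}\,e^{-\beta|x_2|/4}|\phi(x)| .
$$
This function is integrable, by the Cauchy--Schwarz inequality in $x_2$ and the bound on $N$. So $\Phi$ is holomorphic in $\mathcal U$. For small real $\vartheta$ we have $\Phi(i\mu\sin\vartheta)=A(\cos\vartheta,\sin\vartheta)=0$. Hence $\Phi\equiv0$, which means that
$$
\int_\R e^{\gamma t}\hat g(t,\eta)\,dt=0\qquad\text{for all real $\eta$ with }\gamma(\eta)<\sigma .
$$
We multiply this identity by $e^{-\gamma x_1}/(2\gamma)$ and subtract it from (\ref{eq:rep}) to get
$$
\hat\phi(x_1,\eta)=-\frac1\gamma\int_{x_1}^\infty\sinh(\gamma(t-x_1))\,\hat g(t,\eta)\,dt .
$$
Here $0\le\sinh(\gamma(t-x_1))\le\frac12e^{\sigma(t-x_1)}$. Thus (\ref{eq:point}) holds for these $\eta$ as well, and the claim is proved.

By iteration, (\ref{eq:claim}) holds for all $\sigma\ge0$. Choose $t_0>0$ such that $c_0\int_{t_0}^\infty e^{-\beta t}dt\le\mu$. Splitting the integral in (\ref{eq:claim}) at $t_0$, we find
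$$
M(\sigma)\le\tfrac12M(\sigma)+c\,e^{\sigma t_0},
$$
with $c$ independent of $\sigma$. Therefore $N(t)\le2c\,e^{\sigma(t_0-t)}$. Letting $\sigma\to\infty$, we see that $\phi$ vanishes on the half plane $\{x_1>t_0\}$. Since $|\Delta\phi|\le c|\phi|$, Proposition \ref{P:UC} gives $\phi\equiv0$. Then $m$ takes only the values $\pm\nu$, and so it is constant.
\QED

\subsection{Proof of Theorem \ref{T:2}}

Let $\psi_j,f_j,\phi_j,g_j,A_j$ be the functions associated with $m^j$, $j=1,2$. We take $z\in\R^2$ with $R=|z|$ large, and write $u^z=u(\cdot-z)$. Let $\B$ be the symmetric real bilinear form on $H^1(\R^2;\C)$ determined by $\B(u,u')=\Re\int\overline{Lu}\,u'$. We put
$$
W(z)=\B(\psi_1,\psi_2^z)=\Re\int\overline{f_1}\,\psi_2^z=\Re\int\overline{\psi_1}\,f_2^z .
$$
We shall use the elementary bound
\begin{equation}\label{eq:conv}
\int e^{-\beta(|x|+|x-z|)}dx\le cR^2e^{-\beta R}.
\end{equation}

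\paragraph{Step 1: gluing.}
We construct $m\in\M$ with $\deg m=\deg m^1+\deg m^2$ and
\begin{equation}\label{eq:glue}
E(m)=E(m^1)+E(m^2)-W(z)+O(R^2e^{-5\beta R/4}).
\end{equation}
Take smooth functions $0\le\chi_j\le1$ with $|\nabla\chi_j|\le2$, such that
$$
\chi_1=0\text{ in }B_{R/4}(z),\quad\chi_1=1\text{ outside }B_{R/4+1}(z),
$$
$$
\chi_2=0\text{ in }B_{R/4}(0),\quad\chi_2=1\text{ outside }B_{R/4+1}(0).
$$
Let $u_1=\chi_1\psi_1$, $u_2=\chi_2\psi_2^z$ and $U=\R^2\setminus(B_{R/4}(0)\cup B_{R/4}(z))$. We define three maps in $\M$ by the following table.
$$
\begin{array}{c|ccc}
&B_{R/4}(0)&B_{R/4}(z)&U\\ \hline
m&m^1&(m^2)^z&\Gamma(u_1+u_2)\\
\tilde m^1&m^1&\nu&\Gamma(u_1)\\
\tilde m^2&\nu&(m^2)^z&\Gamma(u_2)
\end{array}
$$
The integrals defining $\deg m$ and $\deg m^1+\deg m^2$ differ by $o(1)$ as $R\to\infty$. So these integers coincide for large $R$.

The maps $\tilde m^1$ and $m^1$ differ only in $B_{R/4+1}(z)$. There, by Lemma \ref{L:decay}, both are within $ce^{-3\beta R/4}$ of $\nu$ in $C^1$. Arguing in the same way for $\tilde m^2$, we get
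\begin{equation}\label{eq:g1}
E(\tilde m^j)=E(m^j)+O(R^2e^{-3\beta R/2}),\qquad j=1,2 .
\end{equation}

The energy density of $\Gamma(u)$ is a smooth function of $P=(u,\nabla u)$ near $P=0$. It equals
$$
\frac12|\nabla u|^2+\Re\big(i\,\bar u\,a\cdot\nabla u\big)+\frac h2|u|^2+\mathcal R(P),
$$
where $\mathcal R(0)=0$ and $|D^2\mathcal R(P)|\le c|P|$. The quadratic part is the density of $\frac12\B(u,u)$, and
$$
|\mathcal R(P_1+P_2)-\mathcal R(P_1)-\mathcal R(P_2)|\le c\,|P_1||P_2|\,(|P_1|+|P_2|).
$$
For $P_j=(u_j,\nabla u_j)$ and $x\in U$, the right hand side is at most $ce^{-\beta R/4}e^{-\beta(|x|+|x-z|)}$. In each of the two balls, one of the functions $u_j$ vanishes. Hence (\ref{eq:conv}) gives
\begin{equation}\label{eq:g2}
E(m)=E(\tilde m^1)+E(\tilde m^2)+\B(u_1,u_2)+O(R^2e^{-5\beta R/4}).
\end{equation}

The functions $(1-\chi_1)\psi_1$ and $(1-\chi_2)\psi_2^z$ have disjoint supports. Therefore
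$$
\begin{aligned}
\B(u_1,u_2)&=W(z)-\Re\int(1-\chi_2)\overline{f_1}\,\psi_2^z-\Re\int(1-\chi_1)\overline{\psi_1}\,f_2^z\\
&=-W(z)+\Re\int\chi_2\,\overline{f_1}\,\psi_2^z+\Re\int\chi_1\,\overline{\psi_1}\,f_2^z .
\end{aligned}
$$
On the support of $\chi_2$ we have $|f_1|\le ce^{-\beta R/4}e^{-\beta|x|}$, and similarly for $f_2^z$ on the support of $\chi_1$. By (\ref{eq:conv}), the last two integrals are $O(R^2e^{-5\beta R/4})$. Together with (\ref{eq:g1}) and (\ref{eq:g2}), this proves (\ref{eq:glue}).

\paragraph{Step 2: the interaction term.}
Let $K$ be the decaying fundamental solution of $-\Delta+\mu^2$. It is positive and locally integrable, and
$$
K(x)=(8\pi\mu|x|)^{-1/2}e^{-\mu|x|}(1+o(1))\qquad\text{as }|x|\to\infty .
$$
Since $\phi_2=K*g_2$, we have
$$
W(z)=\Re\Big(e^{-ia\cdot z}\int K(z-y)\,p(y)\,dy\Big),\qquad p(y)=\int\overline{g_1(x)}\,g_2(x-y)\,dx .
$$
Lemma \ref{L:decay} gives $|p(y)|\le ce^{-3\mu|y|/2}$.

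Fix $\omega\in\S^1$ and let $z=R\omega$. For $|y|>R/2$ we have
$$
|p(y)|\le ce^{-3\mu R/10}e^{-\beta|y|}\le ce^{-6\mu R/5}e^{\beta|z-y|}.
$$
As $e^{\beta|x|}K$ is integrable, this region contributes $O(e^{-6\mu R/5})=o(K(z))$. For $|y|\le R/2$, the ratio $K(z-y)/K(z)$ is bounded by $ce^{\mu|y|}$, and it tends to $e^{\mu\omega\cdot y}$ as $R\to\infty$. Moreover, $\int e^{\mu\omega\cdot y}p(y)\,dy=\overline{A_1(\omega)}A_2(-\omega)$. By dominated convergence,
$$
W(R\omega)=K(R\omega)\Big(\Re\big(e^{-iR\,a\cdot\omega}\,\overline{A_1(\omega)}A_2(-\omega)\big)+o(1)\Big).
$$

\paragraph{Step 3: conclusion.}
By $H1)$ and Lemma \ref{L:Rellich}, each of the conditions $a\cdot\omega\ne0$, $A_1(\omega)\ne0$, $A_2(-\omega)\ne0$ defines an open dense subset of $\S^1$. Fix $\omega$ satisfying all three. There are arbitrarily large $R$ for which $e^{-iR\,a\cdot\omega}\overline{A_1(\omega)}A_2(-\omega)$ is real and positive. Since $\frac54\beta>\mu$, the error in (\ref{eq:glue}) is $o(K(R\omega))$. For such $R$ we get
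$$
E(m)=E(m^1)+E(m^2)-K(R\omega)\big(|A_1(\omega)A_2(-\omega)|+o(1)\big),
$$
and the theorem follows.
\QED

\subsection{Proof of Theorem \ref{T:3}}

We now assume $H1)$, $H2)$ and $h>h_*$. By Theorem \ref{T:1}, $h>|a|^2$, all the $I_k$ are finite, and
\begin{equation}\label{eq:4pi}
I_0=0,\qquad I_j<4\pi|j|\quad\text{for }j\ne0 .
\end{equation}
The next lemma is a concentration-compactness argument \cite{Lions}, of the kind used for sphere valued maps in \cite{BC1,LY,Me}.

\begin{Lemma}\label{L:split}
Let $k\ne0$ and let $m_n$ be a minimizing sequence for $I_k$. After translations and passing to a subsequence, $m_n$ converges weakly to a map $m\in\M$ such that
$$
k_1:=\deg m\ne0,\qquad E(m)=I_{k_1},\qquad I_k=I_{k_1}+I_{k-k_1}.
$$
If $k_1=k$, the convergence is strong.
\end{Lemma}

\proof
The sequence $v_n=m_n-\nu$ is bounded in $H^1$ by $ii)$ in Theorem \ref{T:1}. Take cut-off functions $\chi_i$ with $\sum_i\chi_i^3=1$ and uniformly bounded gradients, supported in unit balls with bounded overlap. Put $V(u)=\int u\cdot(\partial_1u\times\partial_2u)$. Notice that $\int\partial_1v_n\times\partial_2v_n=0$, and that the integrand of $V(\chi_iv_n)$ is $\chi_i^3$ times that of $V(v_n)$. Hence Proposition \ref{P:Wente} gives
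$$
4\pi|k|=|V(v_n)|=\Big|\sum_iV(\chi_iv_n)\Big|\le c\,\|v_n\|^2_{H^1}\sup_{x\in\R^2}\|v_n\|_{H^1(B_1(x))}.
$$
After translations we may assume that
\begin{equation}\label{eq:nonv}
\liminf_{n\to\infty}\|v_n\|_{H^1(B_1)}>0 .
\end{equation}
Along a subsequence, $v_n\to v$ weakly in $H^1$, in $L^2_{\rm loc}$ and almost everywhere. Then $m=\nu+v\in\M$. Let $k_1=\deg m$.

Choose $T_n\to\infty$ so slowly that $\|v_n-v\|_{L^2(B_{2T_n})}\to0$. Lemma \ref{L:cut} with $T=T_n$ provides maps $m_n'$ and $m_n''$. The difference $r_n=m_n'-m$ tends to zero in $L^2$, weakly in $H^1$ and almost everywhere. Since $E$ is a quadratic form in $m-\nu$, (\ref{eq:DMI}) gives
$$
E(m_n')=E(m)+\tfrac12\|\nabla r_n\|^2_{L^2}+o(1).
$$
By dominated convergence, $m_n'\times\partial_im\to m\times\partial_im$ in $L^2$ for $i=1,2$. We insert $\nabla m_n'=\nabla m+\nabla r_n$ in the degree integral. The mixed terms tend to zero, and so
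$$
4\pi\,|\deg m_n'-k_1|=\Big|\int m_n'\cdot(\partial_1r_n\times\partial_2r_n)\Big|+o(1)\le\tfrac12\|\nabla r_n\|^2_{L^2}+o(1).
$$
Passing to a subsequence, we may assume that the integers $j=\deg m_n'-k_1$ and $l=\deg m_n''$ do not depend on $n$. We may also assume that $\frac12\|\nabla r_n\|_{L^2}^2\to\Lambda$ and $E(m_n'')\to E''$. Then $k=k_1+j+l$, and
$$
I_k=E(m)+\Lambda+E''\ge I_{k_1}+4\pi|j|+I_l\ge I_{k_1}+I_j+I_l\ge I_k .
$$
Equality must hold throughout. By (\ref{eq:4pi}) we infer that $j=0$, and then
$$
\Lambda=0,\qquad E(m)=I_{k_1},\qquad E''=I_l,\qquad I_k=I_{k_1}+I_{k-k_1}.
$$
In particular $r_n\to0$ in $H^1$, so $m$ is not constant by (\ref{eq:nonv}). By $ii)$ in Theorem \ref{T:1}, the only minimizer in $\M_0$ is the constant map. Hence $k_1\neq0$.

If $k_1=k$, then $l=0$ and $E(m_n'')\to0$. The same inequality gives $m_n''-\nu\to0$ in $H^1$, and thus $m_n-m\to0$ in $H^1$.
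\QED

\paragraph{Proof of $i)$ and $ii)$}
The case $k=0$ follows from $ii)$ in Theorem \ref{T:1}. Let $k\ne0$ and take any minimizing sequence. Lemma \ref{L:split} gives a minimizer $m^1$ of degree $k_1\neq0$, and it suffices to show that $k_1=k$.

Suppose not. We apply the lemma again, to a minimizing sequence for $I_{k-k_1}$. This gives a minimizer $m^2$ of degree $k_2\ne0$ such that
$$
I_k=I_{k_1}+I_{k_2}+I_{k-k_1-k_2}.
$$
Both $m^1$ and $m^2$ are nonconstant critical points, so Theorem \ref{T:2} yields $I_{k_1+k_2}<I_{k_1}+I_{k_2}$. Therefore
$$
I_k>I_{k_1+k_2}+I_{k-k_1-k_2},
$$
which contradicts (\ref{eq:sub}). Minimizers are smooth by Lemma \ref{L:decay}.

\paragraph{Proof of $iii)$}
Apply Theorem \ref{T:2} to minimizers of degrees $k$ and $l$.
\QED

\section{Two limiting cases}\label{S:limit}

\subsection{Perpendicular field}

Here both $H1)$ and $H2)$ fail. The next statement is a consequence of Melcher's lower bound \cite{Me}. We recall the short argument.

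\begin{Proposition}\label{P:normal}
For the bulk interaction, $\nu=e_3$ and $h\ge\kappa^2$, one has $I_k=4\pi k$ for every $k\ge1$, and $I_k$ is not achieved.
\end{Proposition}

\proof
With $X_j=\partial_jm-\kappa\,e_j\times m$, a direct computation gives
$$
\tfrac12|X_1+m\times X_2|^2=\tfrac12|\nabla m|^2+\kappa\,v\cdot\curl v+\tfrac{\kappa^2}2(1-m_3)^2-m\cdot(\partial_1m\times\partial_2m).
$$
Since $\frac12|v|^2=1-m_3$, it follows that
$$
E(m)\ge4\pi\deg m+\frac{\kappa^2}2\int(1-m_3^2).
$$
The last integral is positive unless $m$ is constant. On the other hand, $I_k\le4\pi k$ by (\ref{eq:sub}).
\QED

\subsection{Interaction vectors parallel to the field}

Assumption $H1)$ alone does not guarantee existence.

\begin{Proposition}
Let $D_j=a_j\nu$ for $j=1,2$, and let $h>|a|^2$. Then $I_k=4\pi|k|$, and $I_k$ is not achieved for any $k\neq0$.
\end{Proposition}

\proof
Given $m\in\M_k$, put $m_t=e^{-ita\cdot x}\psi+(1+w)\nu$. This is a continuous path in $\M$, so $\deg m_t=k$. With $\tilde m$ denoting its value at $t=1$, we have
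$$
E(m)=\frac12\int\big(|\nabla\tilde m|^2+h|v|^2-|a|^2|\psi|^2\big)\ge4\pi|k|+\frac{h-|a|^2}2\int|v|^2 .
$$
We conclude by (\ref{eq:sub}).
\QED

\appendix
\section{Examples}\label{A:ex}

\noindent{\bf Example 1.}
Let $D_1,D_2$ be orthogonal, of length $\kappa$, and lie in the plane of the film. This includes the bulk and the interfacial interactions. Let $\theta$ be the angle between $\nu$ and $D_1\times D_2=\pm\kappa^2e_3$. Then
$$
|a|=\kappa\sin\theta,\qquad |\nu\times b_1\pm b_2|=\kappa(1\pm\cos\theta).
$$
Thus $H1)$ and $H2)$ hold exactly when $0<\theta<\pi$. This proves Corollary \ref{C:tilt}. Moreover, $\kappa^2\sin^2\theta\le h_*\le\kappa^2$.

\medskip
\noindent{\bf Example 2.}
If in Example 1 the field lies in the plane of the film, then $h_*=\kappa^2$. In this case minimizers exist in all degrees for $h>\kappa^2$, while all the infima equal $-\infty$ for $h<\kappa^2$.

\medskip
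\noindent{\bf Example 3.}
Let $D_1\neq0$ and $D_2=0$, as in a monoaxial helimagnet. Then Theorem \ref{T:3} applies whenever $\nu$ is neither parallel nor orthogonal to $D_1$.

\section{On the quoted results}\label{A:tools}

The degree is continuous on $\M$ with respect to the $H^1$ distance, and it takes integer values; see \cite{BC1} and \cite[Section 2]{Me}. Besides this fact and standard linear elliptic theory, we use the following three results.

\begin{Proposition}[{\cite[Theorem 1.1]{ST}}]\label{P:ST}
Let $u\in H^1(B_1;\R^3)$ solve $-\Delta u=\Omega\cdot\nabla u+F$ weakly, where $\Omega\in L^2(B_1;so(3)\otimes\R^2)$ and $F\in L^{3/2}(B_1)$. Then $u\in W^{2,3/2}_{\rm loc}(B_1)$. If $\|\Omega\|_{L^2}$ is smaller than an absolute constant, then
$$
\|u\|_{W^{2,3/2}(B_{1/2})}\le c\,\big(\|F\|_{L^{3/2}(B_1)}+\|u\|_{L^1(B_1)}\big).
$$
\end{Proposition}

\begin{Proposition}[\cite{We,BC2}]\label{P:Wente}
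For $u\in H^1_0(B_1;\R^3)\cap L^\infty$ one has
$$
\Big|\int_{B_1}u\cdot(\partial_1u\times\partial_2u)\Big|\le c\,\|\nabla u\|^3_{L^2}.
$$
\end{Proposition}

\begin{Proposition}[\cite{Ca}]\label{P:UC}
If $\phi\in C^2(\R^2;\C)$ satisfies $|\Delta\phi|\le c|\phi|$ and vanishes on a nonempty open set, then $\phi\equiv0$.
\end{Proposition}

\end{document}
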